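\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\hOm}{\hat\Omega}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{Well-posedness for the plasma--vacuum interface problem\\ without stability conditions}
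\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Without surface tension, the existence theory for the plasma--vacuum interface in ideal incompressible magnetohydrodynamics relies on non-collinear magnetic fields or on the Taylor sign condition. We prove local existence and uniqueness with neither assumption, for data of Gevrey class $2$. The result holds in three dimensions, for large data and plasmas of any shape, and includes the free boundary Euler equations with vorticity. The class is sharp: for a nearly flat layer released from rest above a vacuum, a smooth solution exists if and only if the initial interface is of Gevrey class $2$. The proof adapts the solution-dependent, unequally weighted energies that G\'erard-Varet and Masmoudi introduced for the Prandtl system.
\end{abstract}

\section{Introduction}

We study an inviscid, incompressible and perfectly conducting plasma, separated by a free surface from a vacuum magnetic field. This is a basic model of magnetic confinement \cite{BFKK,KS}. The container $\cD$ is a bounded connected open subset of $\R^3$ or of $\T^2\times\R$, where $\T=\R/2\pi\Z$. At time $t$, a closed connected surface $\Gamma_t\subset\cD$ divides it into two connected regions, the plasma $\Om_t$ and the vacuum $\hOm_t$. In $\Om_t$, the velocity $u$, the magnetic field $B$ and the total pressure $q$ satisfy
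\begin{equation}\label{mhd}
\left\{
\begin{aligned}
\pa_t u+u\cdot\na u+\na q&=B\cdot\na B-ge_3,\\
\pa_t B+u\cdot\na B&=B\cdot\na u,\\
\dv u=\dv B&=0,
\end{aligned}
\right.
\end{equation}
where $g\in\R$ is the gravity. In $\hOm_t$, the magnetic field $H$ satisfies
\begin{equation}\label{vac}
\curl H=0,\qquad \dv H=0.
\end{equation}
Let $n$ be the unit normal pointing out of the plasma. Let $\Sigma$ be the part of $\pa\cD$ that touches the plasma, which may be empty. The surface $\Gamma_t$ moves with normal speed $u\cdot n$, and
\begin{equation}\label{bc}
B\cdot n=H\cdot n=0,\quad q=\hat q:=\tfrac12|H|^2\quad\mbox{on }\Gamma_t,\qquad u\cdot n=B\cdot n=0\quad\mbox{on }\Sigma .
\end{equation}
The wall is a perfect conductor. Hence the normal component of $H$ on the wall and the fluxes of $H$ through the cuts of $\hOm_t$ do not depend on time. To express this, let $\beta(t)=\iota_H\,dx$ be the flux $2$-form of $H$. Let $\psi(t)$ be a family of diffeomorphisms from $\hOm_0$ to $\hOm_t$, equal to the identity at $t=0$ and on the wall. The condition is
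\begin{equation}\label{flux}
\int_{\hOm_0}\big(\psi(t)^*\beta(t)-\beta(0)\big)\wedge\vartheta=0\quad\mbox{for all closed $1$-forms $\vartheta$ smooth up to the boundary.}
\end{equation}
It does not depend on the choice of $\psi$, because $\beta(0)$ is closed and its restriction to $\Gamma_0$ vanishes. For $B=H=0$, we recover the free boundary Euler equations.

\medskip
In the absence of surface tension, the Sobolev theory of this problem uses one of two stabilizing mechanisms.
\begin{itemize}
\item {\em Non-collinearity:} $B\times H\neq0$ at every point of the interface. Under this condition, Secchi and Trakhinin \cite{ST} solved the compressible problem. In the incompressible case, the linearized equations were treated in \cite{MTT}, and the nonlinear ones by Sun, Wang and Zhang \cite{SWZ} for graphs and by Liu and Xin \cite{LX} for general interfaces.
\item {\em The Taylor sign condition:} $\mathfrak a:=-\pa_n(q-\hat q)>0$ on the interface. This is the usual hypothesis for the Euler equations \cite{Wu,Lin,SZ}. For magnetohydrodynamics, a priori estimates are given in \cite{HL14}, and existence with zero vacuum field is proved in \cite{GW,IPTT}. See \cite{Tr} for a linear estimate with collinear fields, and \cite{LX} for the limit of vanishing surface tension.
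\end{itemize}
Both conditions are restrictive. Since $B$ and $H$ are tangent to the interface, the first can hold only if the interface is a torus. It fails everywhere if there is no surface current. The second fails, for instance, when the field supports the plasma against gravity \cite{KS}. When both fail, ill-posedness in Sobolev spaces is known in several settings \cite{Eb,Tr,HL20,Hao}. This leaves open the question of the class of data, if any, in which the general problem can be solved.

\medskip
Frozen coefficients suggest an answer. A surface wave with large wave vector $k$ has a growth rate $\lambda$ given by
\begin{equation}\label{disp}
(\lambda+iu\cdot k)^2=-(B\cdot k)^2-(H\cdot k)^2-\mathfrak a\,|k| .
\end{equation}
Thus $\mathrm{Re}\,\lambda\lesssim|k|^{1/2}$, which points to the Gevrey class $2$. However, the magnetic terms in \eqref{disp} are of second order, and treating them as perturbations would require analytic data. One has to use their sign, although they degenerate at the points of collinearity and although $H$ depends on the interface in a nonlocal way.

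\medskip
{\em We prove that \eqref{mhd}--\eqref{flux} is locally well-posed for all data of Gevrey class $2$, and that this regularity is necessary in the Rayleigh--Taylor configuration.} The closest earlier result is due to Su \cite{Su}, who solved the two-dimensional water wave equations with point vortices in Gevrey class $2$ without the Taylor sign. Fluid interfaces with analytic data are treated in \cite{SS}. We know of no earlier existence theorem for the three-dimensional plasma--vacuum problem, without surface tension, that covers general data violating both conditions. Our necessity result is in the spirit of \cite{Leb,KL}, where analyticity is shown to be necessary for vortex sheets.

\section{Statement of the results}\label{sec:statements}

A function is of Gevrey class $G^m$ if $|\pa^\alpha f|\le C^{|\alpha|+1}(|\alpha|!)^m$ for some $C$ and all $\alpha$. We write $\Gamma,\Om,\hOm$ for the initial configuration and $\nu$ for the normal $n$ on $\Gamma$. Except in the necessity part of Theorem \ref{thm2}, $\Gamma$ and $\pa\cD$ are of class $G^2$.

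\medskip
We measure Gevrey regularity with vector fields tangent to $S=\Gamma\cup\pa\cD$. Let $(x',y)\in S\times(-3d,3d)$ be tubular coordinates, with $\pa_y=\nu$ on $\Gamma$. Let $T_k$ be the tangential projection of $e_k$ on $S$. Let $\chi\in G^2(\R)$ be supported in $(-3d,3d)$ and equal to $1$ on $[-2d,2d]$. We denote by $Z_1,\dots,Z_7$ the fields
$$\chi(y)T_k(x')\quad(k=1,2,3),\qquad \chi(y)\,y\,\pa_y,\qquad (1-\chi(2y))\,e_k\quad(k=1,2,3).$$
For a word $I=(i_1,\dots,i_j)$ of length $|I|=j$, we set $Z_I=Z_{i_1}\cdots Z_{i_j}$. These operators act on tensors of the reference domain as Lie derivatives. Physical vectors, such as $u$, $B$ and $n$, are treated as triples of scalar functions. For a Sobolev space $Y$, we define
\begin{equation}\label{norm}
[f]_j=\frac1{j!}\sum_{|I|=j}\|Z_If\|_Y,\qquad \|f\|_{\tau,r;Y}=\sum_{j\ge0}\frac{\tau^j}{j!}(1+j)^r\,[f]_j .
\end{equation}
We omit $\tau$ and $Y$ when they are clear. Any $G^2$ tensor has finite norms for small $\tau$, and on $\Gamma$ the converse holds (Appendix \ref{app:classical}). We fix an integer $s\ge4$, set $\sigma=s-\frac12$, write $|\cdot|_\sigma$ for the norm of $H^\sigma(\Gamma)$, and let
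$$\cX=H^{\sigma+1}(\Gamma)\times H^\sigma(\Gamma)\times H^s(\Om)^3\times H^s(\Om)^3 .$$

We look for the interface in the form $\{x+h(t,x)\nu(x),\ x\in\Gamma\}$. To a small function $h$ we associate the map $\psi$ defined by
\begin{equation}\label{psi}
\left\{
\begin{aligned}
&\Delta^2(\psi-\id)=0\quad\mbox{in $\Om$ and in $\hOm$},\\
&\psi=\id+h\nu,\quad \pa_y\psi=n\circ\psi\quad\mbox{on both sides of }\Gamma,\\
&\psi-\id=\pa_y(\psi-\id)=0\quad\mbox{on }\pa\cD .
\end{aligned}
\right.
\end{equation}
On $\Gamma$, the normal $n\circ\psi$ is an explicit function of $h$ and $dh$. If $|h|_{\sigma+1}$ is small, $\psi$ is a diffeomorphism of $\overline\cD$ that sends $\Om$ to the plasma and $\hOm$ to the vacuum.

\begin{theorem}\label{thm1}
Let $s\ge4$ and $g\in\R$. Let $u_0,B_0$ be of class $G^2$ on the closure of $\Om$, and $H_0$ of class $G^2$ on the closure of $\hOm$. Assume that the three fields are divergence free, that $\curl H_0=0$, and that
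$$B_0\cdot n=H_0\cdot n=0\ \mbox{ on }\Gamma,\qquad u_0\cdot n=B_0\cdot n=0\ \mbox{ on }\Sigma .$$
Then there exist $T>0$ and a unique solution of \eqref{mhd}--\eqref{flux} with these data such that
\begin{equation}\label{class}
\Xi:=(h,\pa_th,u\circ\psi,B\circ\psi)\in C^1([0,T];\cX),\qquad \sup_{[0,T]}\|\Xi\|_{\tau,0;\cX}<\infty\ \mbox{ for some }\tau>0 .
\end{equation}
This solution is of class $C^{s-2}$ in $(t,x)$ up to the boundary, and each $\Gamma_t$ is of class $G^2$.
\end{theorem}

The next theorem shows that the index $2$ cannot be increased.

\begin{theorem}\label{thm2}
Let $\cD=\T^2\times(-1,1)$ and $g>0$. There exists $\delta>0$ with the following property. Let $\|b\|_{C^{10}(\T^2)}\le\delta$, $\Om=\{b(x_1,x_2)<x_3<1\}$ and $u_0=0$. Assume that
\begin{itemize}
\item[(i)] either $B_0=0$ and $H_0=0$,
\item[(ii)] or $b=b(x_2)$, $B_0=B_*e_1$ and $H_0=H_*e_1$, with constants $B_*,H_*$.
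\end{itemize}
Then \eqref{mhd}--\eqref{flux} has a solution of class $C^{10}$ on some interval $[0,T]$, $T>0$, independent of $x_1$ in case (ii), if and only if $b\in G^2(\T^2)$.
\end{theorem}

In particular, for every $m>2$ there are arbitrarily small $G^m$ perturbations of an equilibrium from which no smooth solution starts.

\medskip
The proof of Theorem \ref{thm1} is modelled on the work of G\'erard-Varet and Masmoudi \cite{GVM}, who solved the Prandtl system across a curve where monotonicity fails. They subtract two equations, with coefficients depending on the solution, so that the term which loses a derivative cancels. The resulting energy is not quadratic, and it degenerates on the critical curve. They complete it by a second energy carrying a different power of the number $j$ of derivatives. The powers are chosen so that the exchanges between the two are bounded by the derivative of the total energy with respect to the Gevrey radius. We use the same two steps, with the set of collinearity in place of the critical curve.

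\medskip
We first rewrite the equations. We identify functions on the moving domains with their compositions with $\psi$. The operators $\na$, $\dv$, $\curl$, $\Delta$ refer from now on to the physical variables, and $\pa_a$ is the derivative along a vector field $a$ of the reference domain. With $z^\pm=u\pm B$ and $D^\pm=\pa_t+z^\pm\cdot\na$, the evolution equations in \eqref{mhd} read
\begin{equation}\label{elsasser}
D^\mp z^\pm+\na q+ge_3=0 .
\end{equation}
The pressure gradient contains two derivatives of $h$. To remove it from the bulk, we use unknowns $m^\pm$ that differ from $z^\pm$ by gradients, as in the impulse formulation \cite{Os}.

Let $U=(h,\dot h,m^+,m^-)\in\cX$ with $h$ small. The map $\psi$ is given by \eqref{psi}, and $\dot\psi$ denotes its derivative with respect to $h$ in the direction $\dot h$. The field $H$ is given by \eqref{vac} and \eqref{flux}. We define $z^\pm=m^\pm-\na\phi^\pm$ through the Neumann problem
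\begin{equation}\label{defz}
\dv z^\pm=\varkappa\quad\mbox{in }\Om,\qquad (z^\pm-\dot\psi)\cdot n=0\quad\mbox{on }\pa\Om .
\end{equation}
The constant $\varkappa$ is fixed by the solvability condition, and is the same for both signs. We define $q$ by
\begin{equation}\label{defq}
\Delta q=-\tr(\na z^+\na z^-),\qquad q=\hat q\ \mbox{ on }\Gamma,\qquad \pa_nq=z^+\cdot(z^-\cdot\na)n-gn_3\ \mbox{ on }\Sigma .
\end{equation}
Let $\PP$ be the Leray projector of the plasma region onto divergence free fields tangent to the boundary. We set
\begin{equation}\label{defV}
\begin{gathered}
V^\pm=(d\psi)^{-1}(z^\pm-\dot\psi),\qquad K^\pm=-\PP\sum_k(m^\pm-z^\pm)_k\na z_k^\mp,\\
a_0=\tfrac12(V^++V^-)|_\Gamma,\qquad a_1=\tfrac12(V^+-V^-)|_\Gamma,\qquad a_2=(d\psi)^{-1}H|_\Gamma .
\end{gathered}
\end{equation}
The fields $V^\pm$ are tangent to $\pa\Om$, and the $a_i$ are tangent to $\Gamma$. Let $\na_\Gamma$ be the Levi-Civita connection of $\Gamma$, and let $\epsilon_0=1$, $\epsilon_1=\epsilon_2=-1$. We introduce
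\begin{equation}\label{defP}
\begin{aligned}
\cP f&=\pa_t^2f+2\pa_{a_0}\pa_tf+\sum_i\epsilon_i\na_\Gamma^2f(a_i,a_i),\\
\cQ&=2\dot h\,\pa_{a_0}\nu+\sum_i\epsilon_i\Big(\na^2_\Gamma\id(a_i,a_i)+h\na_\Gamma^2\nu(a_i,a_i)+2\pa_{a_i}h\,\pa_{a_i}\nu\Big),\\
R&=-(n\cdot\nu)^{-1}\,n\cdot(\na q+\na\hat q+ge_3+\cQ).
\end{aligned}
\end{equation}

Suppose that $U$ depends on time, with $\dot h=\pa_th$. In reference variables, $D^\pm=\pa_t+\pa_{V^\pm}$. On $\Gamma$ we have $z^\pm=D^\pm\psi$ and $H=\pa_{a_2}\psi$. Moreover $\na\hat q=H\cdot\na H$, and $n$ is orthogonal to the tangential derivatives of $\psi$. Hence $n\cdot\cP\psi=n\cdot D^\mp z^\pm-n\cdot\na\hat q$. Since $\cP\psi=(\cP h)\nu+\cQ$, we obtain
\begin{equation}\label{identity}
(n\cdot\nu)(\cP h-R)=n\cdot(D^\mp z^\pm+\na q+ge_3)\quad\mbox{on }\Gamma .
\end{equation}
The system that we solve is
\begin{equation}\label{reduced}
\cP h=R\ \mbox{ on }\Gamma,\qquad \pa_tm^\pm+\pa_{V^\mp}m^\pm=K^\pm\ \mbox{ in }\Om,\qquad U=(h,\pa_th,m^+,m^-),
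\end{equation}
with initial value $U_0=(0,\,u_0\cdot\nu,\,u_0+B_0,\,u_0-B_0)$. A second order equation for the interface was already the basis of \cite{SWZ}. There $a_1$ and $a_2$ are independent, so that $\cP$ is strictly hyperbolic. Here it is only weakly hyperbolic.

\medskip
The cancellation takes place in $R$. Each of $\pa_nq$ and $\pa_n\hat q$ contains two derivatives of $h$, but their sum contains only one. To see this, we reflect the vacuum equation across the moving interface and subtract it from the pressure equation (Lemma \ref{lem:cancel}). The underlying fact, that the inner and outer Dirichlet--Neumann operators differ by an operator of order zero, is known in Sobolev spaces \cite{SZ,SWZ}. We need it in Gevrey norms, with no loss in the radius $\tau$.

\medskip
Let $h_I=Z_Ih$ and $D=\pa_t+\pa_{a_0}$. Our energy is $\cE_r(t,\tau)=E^w_r+E^d_r+E^b_r$, with the following three parts.
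\begin{itemize}
\item The {\em wave energy} is
$$E^w_r=\sum_{j\ge0}\frac{\tau^j}{j!^2}(1+j)^r\sum_{|I|=j}e_I,\qquad e_I^2=|Dh_I|_\sigma^2+\sum_{i\ge1}|\pa_{a_i}h_I|_\sigma^2 .$$
It depends on the solution through the $a_i$. It does not control $dh_I$ where $B$ and $H$ are collinear.
\item The {\em displacement energy} is
$$E^d_r=\sum_{j\ge0}\frac{\tau^j}{j!^2}(1+j)^{r+1}\sum_{|I|=j}|h_I|_\sigma=\|h\|_{\tau,r+1;H^\sigma}.$$
It does not degenerate, and it carries one more power of $1+j$.
\item The {\em bulk energy} is $E_r^b=\|m^+\|_{\tau,r;H^s}+\|m^-\|_{\tau,r;H^s}$.
\end{itemize}
In the norms \eqref{norm}, a derivative costs two powers of $j$. Decreasing the radius provides only one, since
\begin{equation}\label{dtau}
\pa_\tau(\tau\cE_r)=\cE_{r+1}.
\end{equation}
The extra factor in $E_r^d$ splits the cost equally between the estimates of $E^w_r$ and $E^d_r$. For linear weakly hyperbolic equations, this balance and the index $2$ are classical \cite{Br,CJS}.

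\section{A priori estimates}\label{sec:apriori}

Let $\cU=\{U\in\cX:\ |h|_{\sigma+1}<\rho,\ \|U\|_\cX<A\}$, where $A=\|U_0\|_\cX+1$ and $\rho$ is given by Lemmas \ref{lem:cancel} and \ref{lem:gevrey} below. We choose $\tau_0>0$ so small that $U_0$, and the finitely many fixed $G^2$ tensors used in the proofs, have finite norm $\|\cdot\|_{\tau_0,7}$. We always take $\tau\in[\tau_0/2,\tau_0]$. Constants may depend on $\tau_0$, on $\cU$ and on these tensors.

With the construction of solutions in mind, we estimate the linear system
\begin{equation}\label{linear}
\cP h=F^0,\qquad \pa_tm^\pm+\pa_{V^\mp}m^\pm=F^\pm,\qquad\mbox{where }a_i=a_i(\bar U),\ V^\pm=V^\pm(\bar U).
\end{equation}
Here $\bar U$ is given, and the energy is formed with the same $a_i$. The source $F=(F^0,F^+,F^-)$ is measured in $H^\sigma\times H^s\times H^s$.

\begin{theorem}[Main a priori estimate]\label{thm3}
Let $3\le r\le6$, and let $\bar U:[0,T]\to\cU$ be Lipschitz. Let $U=(h,\pa_th,m^+,m^-)$ solve \eqref{linear}, with $Z_IU\in C^1([0,T];\cX)$ for all $I$. At almost every time such that $\|\bar U\|_0+\|\pa_t\bar U\|_\cX\le M$,
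\begin{equation}\label{main}
\pa_t\cE_r\le C_M\big(\cE_{r+1}+\|\bar U\|_r\,\cE_3\big)+\|F\|_r .
\end{equation}
\end{theorem}
The series on the left is differentiated term by term, with $\tau$ fixed.

\subsection{Preliminaries}

For a nonnegative sequence $\alpha$, we write $\|\alpha\|_r=\sum_j\frac{\tau^j}{j!}(1+j)^r\alpha_j$. For nonnegative numbers $f_I$ indexed by words, we write $[f]_j=\frac1{j!}\sum_{|I|=j}f_I$. The Leibniz rule for $Z_I$ is a sum over the splittings $(J,L)$ of $I$ into two complementary subwords. Each pair of words of lengths $k$ and $j-k$ arises $\binom jk$ times. Therefore
\begin{equation}\label{count}
f_I\le\sum_{(J,L),\ |J|\ge\kappa}f'_Jf''_L\quad\mbox{implies}\quad[f]_j\le\sum_{k=\kappa}^j[f']_k[f'']_{j-k}.
\end{equation}

\begin{lemma}\label{lem:seq}
Let $\alpha,\xi$ be nonnegative sequences, $\kappa\in\{0,1,2\}$ and $r\ge\kappa$. Then
$$\big\|(j+1)\alpha_{j+1}\big\|_r\le\tau^{-1}\|\alpha\|_{r+2},\qquad
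\Big\|\sum_{k=\kappa}^j\alpha_k\xi_{j-k}\Big\|_r\le C_r\big(\|\alpha\|_0\|\xi\|_{r-\kappa}+\|\alpha\|_r\|\xi\|_0\big).$$
\end{lemma}
{\em Proof.} The first inequality is a shift of index. The left side of the second is
$$\sum_{k\ge\kappa,\ l\ge0}(1+k+l)^r\binom{k+l}{k}^{-1}\,\frac{\tau^k\alpha_k}{k!}\,\frac{\tau^l\xi_l}{l!}.$$
If $l\ge k$, then $\binom{k+l}k\ge\binom{k+l}\kappa\ge\frac12(1+l)^\kappa$, so the coefficient is at most $C_r(1+l)^{r-\kappa}$. If $l<k$, it is at most $C_r(1+k)^r$. \hfill$\square$

\medskip
The $Z_k$ span the tangent planes of $\Gamma$, so the first inequality gives
\begin{equation}\label{cost}
\|h\|_{r;H^{\sigma+l}}\le C\|h\|_{r+2l;H^\sigma}=CE^d_{r+2l-1},\qquad l=1,2 .
\end{equation}

We now prove the cancellation. The point is that $R$ and $K^\pm$ do not lose derivatives with respect to $\cX$.

\begin{lemma}\label{lem:cancel}
If $\rho$ is small enough, the following functions of $U$ are real analytic on $\cU$:
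$$\psi\in H^{s+1},\qquad z^\pm,\ H,\ q,\ V^\pm,\ K^\pm\in H^s,\qquad a_i,\ R\in H^\sigma(\Gamma).$$
Their differentials of order $l$ are bounded on $\cU$ by $C^{l+1}l!$. The number $\rho$ does not depend on $A$.
\end{lemma}
The regularity of $\psi$ is meant on each side of $\Gamma$.

\medskip\noindent
{\em Proof. Step 1: the elliptic problems.} The Dirichlet problem for $\Delta^2$ sends Cauchy data in $H^{k-1/2}\times H^{k-3/2}$ to $H^k$, for $k=s,s+1$. So $\psi\in H^{s+1}$ and $\dot\psi\in H^s$ are analytic. Let $\Delta_\psi$ be the physical Laplacian written in reference variables. Its second order coefficients are analytic with values in $H^s$, and its first order coefficients with values in $H^{s-1}$.

The Dirichlet, Neumann and mixed problems for $\Delta_\psi$, with unknown in $H^s$ or $H^{s+1}$, are thus given by bounded operators between fixed spaces, which depend analytically on $h$. In the Neumann problem, the unknown is a function modulo constants together with the constant $\varkappa$. These operators are invertible for $h=0$. By a Neumann series, they have analytic inverses for small $h$.

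The same holds for $H$. Write $\psi^*(H\cdot dx)=d\varphi+\sum_kc_k\vartheta_k$, where the $\vartheta_k$ are smooth closed forms giving a basis of the first cohomology of $\hOm$. Condition \eqref{flux} prescribes $d\psi^*\beta$, the restriction of $\psi^*\beta$ to $\pa\hOm$, and the numbers $\int\psi^*\beta\wedge\vartheta_k$. For $h=0$, the map from $(\varphi,c)$, with $\varphi\in H^{s+1}/\R$, to these data is an isomorphism onto the data compatible with Stokes' formula. The target space does not depend on $h$.

This proves the lemma, except that it gives only $K^\pm\in H^{s-1}$ and $R\in H^{\sigma-1}$. Note that $\cQ\in H^\sigma$.

\medskip\noindent
{\em Step 2: the term $K^\pm$.} We have $\dv K^\pm=0$, $K^\pm\cdot n=0$ on $\pa\Om$, and
$$\curl K^\pm=-\sum_k\na(m^\pm-z^\pm)_k\times\na z_k^\mp .$$
The right side is analytic with values in the algebra $H^{s-1}$. Consider the operator
$$\mathsf T:v\mapsto(v,\dv v,\curl v,v\cdot n),\qquad H^s\to L^2\times H^{s-1}\times H^{s-1}\times H^\sigma(\pa\Om).$$
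It is analytic in $h$, and bounded below for $h=0$ by \eqref{divcurl}. So it has the analytic left inverse $(\mathsf T^*\mathsf T)^{-1}\mathsf T^*$. This expresses $K^\pm$ as an analytic function with values in $H^s$, first for smooth $U$ and then by density.

\medskip\noindent
{\em Step 3: the term $R$.} Let $f=\chi(y)\hat q\in H^s(\hOm)$, where the cutoff is taken in the collar of $\Gamma$ only. Since $\Delta\hat q=|\na H|^2$, we have $\Delta_\psi f\in H^{s-1}$. The function $yf$ vanishes on $\pa\hOm$, and
$$\Delta_\psi(yf)=y\Delta_\psi f+[\Delta_\psi,y]f\in H^{s-1}.$$
Hence $yf\in H^{s+1}(\hOm)$.

Let $\cR(x',y)=(x',-y)$, and let $\tilde f=f\circ\cR$, extended by zero to $\Om$. Then $\Delta_{\psi\circ\cR}\tilde f=(\Delta_\psi f)\circ\cR\in H^{s-1}$. By \eqref{psi}, the vector $\pa_y\psi$ is normal to the interface and is the same on both sides. So $\psi$ and $\psi\circ\cR$ induce the same metric at the points of $\Gamma$. In the collar, we can therefore write
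$$\Delta_\psi-\Delta_{\psi\circ\cR}=d^{ik}\pa_i\pa_k+d^i\pa_i,\qquad d^{ik}\in H^s,\quad d^{ik}|_\Gamma=0,\quad d^i\in H^{s-1}.$$
By Hardy's inequality \eqref{hardy},
$$d^{ik}\pa_i\pa_k\tilde f=\frac{d^{ik}}y\Big(\pa_i\pa_k(y\tilde f)-[\pa_i\pa_k,y]\tilde f\Big)\in H^{s-1}.$$
Thus $\Delta_\psi\tilde f\in H^{s-1}(\Om)$. We subtract this equation from \eqref{defq}. The function $\pi=q-\tilde f$ satisfies $\Delta_\psi\pi\in H^{s-1}$, vanishes on $\Gamma$, and has Neumann data in $H^\sigma(\Sigma)$. So $\pi\in H^{s+1}(\Om)$, and
$$n\cdot(\na q+\na\hat q)=\pa_y\pi|_\Gamma\in H^\sigma(\Gamma).$$
By Step 1, each operation in this argument is analytic.

Finally, all our maps are polynomials in $(\dot h,m^\pm)$ whose coefficients are convergent power series in $h$. The bounds on the differentials follow after decreasing $\rho$. \hfill$\square$

\medskip
These maps are unchanged by a relabelling of the reference domain. This turns analyticity at one Sobolev level into Gevrey estimates. The idea of deriving regularity from such an invariance is known as the parameter trick \cite{An}. The following lemma is proved in Appendix \ref{app:gevrey}.

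\begin{lemma}\label{lem:gevrey}
Let $\rho$ be small enough, and let $\cM$ be one of the maps $a_i,R,V^\pm,K^\pm$, with values in the space given by Lemma \ref{lem:cancel}. There is an increasing function $\Theta$ such that, for $U,U'\in\cU$ and $0\le r\le7$,
\begin{align*}
\|\cM(U)\|_r&\le\Theta(\|U\|_0)\,(1+\|U\|_r),\\
\|\cM(U)-\cM(U')\|_r&\le\Theta(\|U\|_r+\|U'\|_r)\,\|U-U'\|_r .
\end{align*}
\end{lemma}

Under the assumptions of Theorem \ref{thm3}, Lemmas \ref{lem:cancel} and \ref{lem:gevrey} give, for each fixed $k$,
\begin{equation}\label{coef}
\|a_i\|_0+\|V^\pm\|_0+\|a_i\|_{C^k}+|\pa_ta_i|_\sigma\le C_M,\qquad \|a_i\|_r+\|V^\pm\|_r\le C_M(1+\|\bar U\|_r).
\end{equation}
The norms $|a_i|_\sigma$ are bounded on $\cU$. With \eqref{cost}, this gives
\begin{equation}\label{relation}
\|U\|_{r-1}\le C\,\cE_r,\qquad \cE_r\le C\,\|U\|_{r+1},
\end{equation}
{\em where $C$ does not depend on $M$}.

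\subsection{Estimate of the bulk energy}

\begin{proposition}\label{prop:bulk}
Under the assumptions of Theorem \ref{thm3},
$$\pa_tE^b_r\le C_M\big(E^b_{r+1}+\|\bar U\|_rE^b_2\big)+\|F^+\|_r+\|F^-\|_r .$$
\end{proposition}
{\em Proof.} We drop the signs and set $m_I=Z_Im$. Then
$$(\pa_t+\pa_V)m_I=Z_IF-\sum_{(J,L),\ |J|\ge1}\pa_{Z_JV}m_L .$$
The fields $Z_JV$ are tangent to $\pa\Om$. The usual $H^s$ estimate for transport equations and \eqref{product} give
\begin{equation}\label{transport}
\begin{aligned}
\frac d{dt}\|m_I\|_{H^s}\le{}&C\|m_I\|_{H^s}+\|Z_IF\|_{H^s}\\
&+C\sum_{(J,L),\ |J|\ge1}\|Z_JV\|_{H^s}\Big(\|m_L\|_{H^s}+\sum_k\|Z_km_L\|_{H^s}\Big).
\end{aligned}
\end{equation}
By \eqref{count} and Lemma \ref{lem:seq} with $\kappa=1$, the last sum contributes at most
$$C\big(\|V\|_0\|m\|_{r+1}+\|V\|_r\|m\|_2\big).$$
We conclude with \eqref{coef}. \hfill$\square$

\subsection{Estimate of the displacement energy}

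\begin{proposition}\label{prop:disp}
Under the assumptions of Theorem \ref{thm3}, $\ \pa_tE^d_r\le E^w_{r+1}+C_ME^d_r$.
\end{proposition}
{\em Proof.} We have $\pa_th_I=Dh_I-\pa_{a_0}h_I$. By \eqref{skew}, $\frac d{dt}|h_I|_\sigma\le e_I+C_M|h_I|_\sigma$. We multiply by $\tau^j(1+j)^{r+1}/j!^2$ and sum. \hfill$\square$

\subsection{Estimate of the wave energy}

\begin{proposition}\label{prop:wave}
Under the assumptions of Theorem \ref{thm3},
$$\pa_tE^w_r\le C_M\Big(E^w_{r+1}+E^d_{r+1}+\|\bar U\|_r\,(E_2^w+E^d_3)\Big)+\|F^0\|_r .$$
\end{proposition}
Set $p_0=Dh_I$ and $p_i=\pa_{a_i}h_I$ for $i\ge1$. These functions satisfy the symmetric system
\begin{equation*}
\left\{
\begin{aligned}
Dp_0-\sum_{i\ge1}\pa_{a_i}p_i&=\cP h_I+dh_I\Big(\pa_ta_0+\sum_{i\ge0}\epsilon_i(\na_\Gamma)_{a_i}a_i\Big),\\
Dp_i-\pa_{a_i}p_0&=dh_I\big(\pa_ta_i+[a_0,a_i]\big),\qquad i\ge1 .
\end{aligned}
\right.
\end{equation*}
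By \eqref{skew} and \eqref{coef},
\begin{equation}\label{eI}
\frac d{dt}e_I\le C_Me_I+C_M|dh_I|_\sigma+|Z_IF^0|_\sigma+|Z_I\cP h-\cP h_I|_\sigma .
\end{equation}
The term $|dh_I|_\sigma$ is not controlled by $e_I$. By \eqref{cost}, its contribution is at most $C_ME^d_{r+1}$.

It remains to estimate the commutator. We have $Z_k(\na_\Gamma^2f)=\na_\Gamma^2Z_kf-df\circ(Z_k\na_\Gamma)$, where the Lie derivative $Z_k\na_\Gamma$ of the connection is a fixed $G^2$ tensor. With $a_i^J=Z_Ja_i$, the Leibniz rule gives $Z_I\cP h-\cP h_I=\mathsf A_I+\mathsf B_I+\mathsf C_I$, where
\begin{align*}
\mathsf A_I&=2\sum_{(J,L),\ |J|\ge1}\Big(\pa_{a_0^J}\pa_th_L+\sum_i\epsilon_i\na_\Gamma^2h_L(a_i^J,a_i)\Big),\\
\mathsf B_I&=\sum_{(J,J',L),\ |J|,|J'|\ge1}\ \sum_i\epsilon_i\na_\Gamma^2h_L(a_i^J,a_i^{J'}),\\
\mathsf C_I&=-\sum_{(J,J',J'',L),\ |J''|\ge1}\ \sum_i\epsilon_i\,dh_L\big((Z_{J''}\na_\Gamma)(a_i^J,a_i^{J'})\big).
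\end{align*}
The sums run over the splittings of $I$ into complementary subwords. Let $\alpha_j=\sum_i[a_i]_j$. By Lemma \ref{lem:seq}, the convolution $\alpha*\alpha$ satisfies $\|\alpha*\alpha\|_0\le C_M$ and $\|\alpha*\alpha\|_r\le C_M\|\alpha\|_r$.

\subsubsection*{Estimate on $\mathsf C_I$}
Here $h_L$ is differentiated once. By \eqref{count}, Lemma \ref{lem:seq} with $\kappa=0$ and \eqref{cost}, the contribution of $\mathsf C_I$ is at most
$$C_M\big(\|h\|_{r;H^{\sigma+1}}+(1+\|\alpha\|_r)\|h\|_{0;H^{\sigma+1}}\big)\le C_M\big(E^d_{r+1}+\|\bar U\|_rE^d_1\big).$$

\subsubsection*{Estimate on $\mathsf B_I$}
Here $h_L$ is differentiated twice, but at least two letters of $I$ fall on the coefficients. Lemma \ref{lem:seq} with $\kappa=2$ and \eqref{cost} bound the contribution by
$$C_M\big(\|h\|_{r-2;H^{\sigma+2}}+\|\alpha\|_r\|h\|_{0;H^{\sigma+2}}\big)\le C_M\big(E^d_{r+1}+\|\bar U\|_rE^d_3\big).$$

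\subsubsection*{Estimate on $\mathsf A_I$}
When $|J|=1$, the previous argument loses one power of $j$ too many. We use instead that one of the two derivatives of $h_L$ is a derivative controlled by the wave energy. On $\Gamma$, we have $a_i^J=\sum_{k\le3}c^J_{i,k}Z_k$, with $c^J_{i,k}=a_i^J\cdot e_k$. Also,
$$\na_\Gamma^2f(Z_k,a_i)=\pa_{a_i}Z_kf-df\big((\na_\Gamma)_{a_i}Z_k\big).$$
The last term gives a contribution which is estimated like $\mathsf C_I$. The rest of $\mathsf A_I$ is
$$2\sum_{(J,L),\ |J|\ge1}\ \sum_{k\le3}\Big(c^J_{0,k}\,Dh_{kL}-\sum_{i\ge1}c^J_{i,k}\,\pa_{a_i}h_{kL}\Big).$$
Each bracket is bounded in $H^\sigma$ by $C\sum_i|a_i^J|_\sigma\,e_{kL}$. We apply Lemma \ref{lem:seq} with $\kappa=1$ and $\xi_l=(l+1)[e]_{l+1}$. The contribution is at most
$$C\big(\|\alpha\|_0\|\xi\|_{r-1}+\|\alpha\|_r\|\xi\|_0\big)\le C_M\big(E^w_{r+1}+\|\bar U\|_rE^w_2\big).$$
This proves Proposition \ref{prop:wave}. \hfill$\square$

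\subsubsection*{Conclusion}
Theorem \ref{thm3} is the sum of Propositions \ref{prop:bulk}, \ref{prop:disp} and \ref{prop:wave}. We now integrate it in time. Let $\tau(t)=\tau_0e^{-\lambda t}$, and assume that $\|\bar U\|_{\tau(t),0}+\|\pa_t\bar U\|_\cX\le M$ on $[0,T]$. Assume also that
\begin{equation}\label{conditions}
\lambda\ge2C_M,\qquad \lambda T\le\log2,\qquad C_M\int_0^T\|\bar U\|_{\tau(t),r}\,dt\le1 .
\end{equation}
By \eqref{dtau}, \eqref{main} and $\cE_3\le\cE_r$,
$$\frac d{dt}(\tau\cE_r)+\frac\lambda2\,\tau\cE_{r+1}\le C_M\|\bar U\|_r\,\tau\cE_r+\tau\|F\|_r .$$
Define
$$N_r(U)=\sup_{[0,T]}\|U\|_{\tau(t),r-1}+\lambda\int_0^T\|U\|_{\tau(t),r}\,dt .$$
If $\cE_{r+1}$ is integrable in time, Gronwall's lemma and \eqref{relation} yield
\begin{equation}\label{integrated}
N_r(U)\le C_1\Big(\|U(0)\|_{\tau_0,r+1}+\int_0^T\|F\|_{\tau(t),r}\,dt\Big).
\end{equation}
The constant $C_1\ge2$ does not depend on $M$, $\lambda$ or $T$.

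\section{Existence of a Gevrey solution}\label{sec:existence}

\subsection{Approximate system}\label{sub:linear}

We first solve \eqref{linear} with $U(0)=U_0$ and $F=(R,K^+,K^-)(\bar U)$. We assume that $\bar U$ is as above, with $N_6(\bar U)<\infty$, and that \eqref{conditions} holds for $r=6$. By \eqref{landau}, all $Z_I\bar U$ are continuous in time with values in $\cX$.

For $0<\eta\le1$, we add to $\cP$ and to the wave energy the three fields
$$a_{2+k}=\eta Z_k,\qquad \epsilon_{2+k}=-1,\qquad k=1,2,3 .$$
The new operator is strictly hyperbolic. Its coefficients are Lipschitz in $t$ and smooth in $x$. So the first equation in \eqref{linear} has a solution $h\in C^2([0,T];C^\infty(\Gamma))$.

The transport equations are solved by characteristics, since $V^\pm$ is tangent to $\pa\Om$. The inequalities \eqref{transport} for $|I|\le\ell$ form a closed system. We apply them to smooth approximations of $V^\pm$ and $F^\pm$ (Appendix \ref{app:classical}) and pass to the limit. This gives $Z_Im^\pm\in L^\infty(0,T;H^s)$ for all $I$. By the equations, $Z_IU\in C^1([0,T];\cX)$.

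The estimates of Section \ref{sec:apriori} hold uniformly in $\eta$. As we do not yet know that the series converge, we restrict all energies to words of length at most $\ell$. In \eqref{transport} and in the commutators $\mathsf A_I,\mathsf B_I,\mathsf C_I$, the unknown appears only with words of length at most $|I|$. So the only term that leaves the truncated sums is $|dh_I|_\sigma$ in \eqref{eI}, for $|I|=\ell$. If $\ell\ge1/\eta$, it satisfies
$$|dh_I|_\sigma\le C\eta^{-1}e_I\le C(1+\ell)\,e_I,$$
and is bounded by the truncated $E^w_{r+1}$. Thus \eqref{main} holds for the truncated energies, uniformly in $\ell$ and $\eta$.

We integrate in time and let $\ell\to\infty$. We then let $\eta\to0$, using Ascoli's theorem and Fatou's lemma. We obtain a solution of \eqref{linear} that satisfies \eqref{integrated} with $r=6$. For any solution with $N_6(U)<\infty$, the energy $\cE_4$ is bounded, by \eqref{relation}. So \eqref{integrated} applies to it with $r=3$. In particular, the solution is unique in this class.

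\subsection{Uniform bounds and convergence}\label{sub:fixed}

Let $M_1=C_1(\|U_0\|_{\tau_0,7}+1)$. If $U$ is a solution as above with $N_6(U)\le M_1$, then the equations, Lemma \ref{lem:cancel} and \eqref{product} give $\|\pa_tU\|_\cX\le M_2$. The constant $M_2$ depends only on $M_1$, $\tau_0$ and $\cU$. We set $M=M_1+M_2$ and $T=\lambda^{-1}\log2$, and we consider
$$\mathcal B=\big\{\bar U\in\mathrm{Lip}([0,T];\cX):\ \bar U(0)=U_0,\ N_6(\bar U)\le M_1,\ \|\pa_t\bar U\|_\cX\le M_2\big\}.$$
This set contains the constant $U_0$. It is complete for the distance given by $N_3$.

Let $\lambda$ be large. Then every $\bar U\in\mathcal B$ takes its values in $\cU$. Since $\int_0^T\|\bar U\|_6\le M_1/\lambda$, conditions \eqref{conditions} hold. By Lemma \ref{lem:gevrey},
$$\int_0^T\|F\|_6\,dt\le C\,\Theta(M_1)\,(T+M_1/\lambda)\le1 .$$
So \eqref{integrated} shows that the map $\bar U\mapsto U$ sends $\mathcal B$ into itself.

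Let $U,U'$ be the images of $\bar U,\bar U'$. Then $U-U'$ solves \eqref{linear} with the coefficients of $\bar U$ and zero data. With primes for the quantities built from $\bar U'$, the source is
$$R-R'-(\cP-\cP')h',\qquad K^\pm-K'^\pm-\pa_{V^\mp-V'^\mp}\,m'^\pm .$$
The operator $\cP-\cP'$ does not contain $\pa_t^2$. By Lemmas \ref{lem:seq} and \ref{lem:gevrey} and \eqref{product}, the norm $\|\cdot\|_3$ of the source is at most $C_M(1+\|U'\|_5)\|\bar U-\bar U'\|_3$. Hence \eqref{integrated} gives
\begin{equation}\label{contraction}
N_3(U-U')\le C'_M\int_0^T\|\bar U-\bar U'\|_3\,dt\le\frac{C'_M}\lambda\,N_3(\bar U-\bar U').
\end{equation}
For large $\lambda$ the map is a contraction. Its fixed point $U$ solves \eqref{reduced}.

By \eqref{reduced} and the chain rule \eqref{chain}, each $\pa_tZ_IU$ is a smooth function of finitely many $Z_JU$. By induction, $U\in C^\infty([0,T];\cX)$.

\subsection{Return to the original equations}

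Let $z^\pm,q,H$ be built from $U$. We have
$$D^\mp m^\pm=K^\pm,\qquad D^\mp\na\phi^\pm=\na D^\mp\phi^\pm-\sum_k\pa_k\phi^\pm\,\na z_k^\mp .$$
Therefore
$$D^\mp z^\pm=(1-\PP)\sum_k\pa_k\phi^\pm\,\na z_k^\mp-\na D^\mp\phi^\pm$$
is a gradient. Write $D^\mp z^\pm+\na q+ge_3=\na\varrho^\pm$. By \eqref{defz} and \eqref{defq}, we have $\Delta\varrho^\pm=\varkappa'(t)$. On the interface, $\pa_n\varrho^\pm=0$ by \eqref{identity}. On $\Sigma$, differentiating $z^\pm\cdot n=0$ gives $n\cdot D^\mp z^\pm=-z^+\cdot(z^-\cdot\na)n$, so $\pa_n\varrho^\pm=0$ there too. It follows that $\varkappa'=0$ and $\na\varrho^\pm=0$.

At $t=0$, we have $\varkappa=0$, $z^\pm=u_0\pm B_0$ and $H=H_0$. So $z^\pm$ is divergence free and satisfies \eqref{elsasser}. The fields $u=\frac12(z^++z^-)$ and $B=\frac12(z^+-z^-)$ solve \eqref{mhd}. The boundary conditions and \eqref{flux} hold by construction.

The proof of Lemma \ref{lem:gevrey} applies also to $z^\pm$, which gives \eqref{class}. By Lemma \ref{lem:cancel}, $\psi,u,B,q,H$ are smooth in time with values in $H^s\subset C^{s-2}$. Finally $h(t)\in G^2(\Gamma)$ by Appendix \ref{app:classical}. This proves the existence part of Theorem \ref{thm1}.

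\section{Uniqueness}

Consider a second solution in the class \eqref{class}, marked by tildes. Let $t_1$ be the last time up to which it agrees with the solution above, and suppose that $t_1<T$. We first turn it into a solution of \eqref{reduced} for $t$ slightly larger than $t_1$. We solve the linear equations
$$\tilde D^\mp\tilde m^\pm=-\PP\sum_k(\tilde m^\pm-\tilde z^\pm)_k\na\tilde z_k^\mp,\qquad \tilde m^\pm(t_1)=m^\pm(t_1).$$
Step 2 of Lemma \ref{lem:cancel} and the proof of Lemma \ref{lem:gevrey} apply to the right side, as a function of $(\tilde h,\tilde z^\pm,\tilde m^\pm)$. So the argument of Sections \ref{sub:linear} and \ref{sub:fixed}, using only Proposition \ref{prop:bulk}, gives a solution on a short interval. Its Gevrey norm is bounded for some smaller radius.

The field $w=\tilde m^\pm-\tilde z^\pm$ is a gradient at $t_1$. By \eqref{elsasser}, $\tilde D^\mp w+\sum_kw_k\na\tilde z_k^\mp$ is a gradient at all times. So the circulation of $w$ along any loop transported by $\tilde z^\mp$ remains zero, and $w$ remains a gradient. Hence $\tilde z^\pm$ is the field that \eqref{defz} associates with $\tilde U=(\tilde h,\pa_t\tilde h,\tilde m^+,\tilde m^-)$. The pressure of any solution satisfies \eqref{defq}. By \eqref{identity}, $\tilde U$ solves \eqref{reduced}.

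We take $t_1$ as initial time, and decrease $\tau_0$ and the time interval. Then $U$ and $\tilde U$ are Lipschitz, take values in $\cU$, and are bounded for $\|\cdot\|_{\tau_0,6}$. For $\lambda$ large and an interval of length $\lambda^{-1}\log2$, the estimate \eqref{contraction} gives $N_3(U-\tilde U)\le\frac12N_3(U-\tilde U)$. So the solutions agree beyond $t_1$, a contradiction. This completes the proof of Theorem \ref{thm1}.

\medskip
If the initial term in \eqref{integrated} is kept, the same estimate shows that, for fixed $\Gamma$ and $H_0$, the map $U_0\mapsto U$ is locally Lipschitz from $\|\cdot\|_{\tau_0,7}$ to $N_3$.

\section{Necessity of the Gevrey regularity}

We prove Theorem \ref{thm2}. If $b\in G^2$, Theorem \ref{thm1} with $s=12$ gives a solution of class $C^{10}$. In case (ii), the data and the class \eqref{class} are invariant under translations in $x_1$. By uniqueness, so is the solution.

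Conversely, consider a solution of class $C^{10}$. In case (i), $B$ and $H$ remain zero. In case (ii), $\pa_1u=0$, so the induction equation gives $B=B_*e_1$. Also $H=H_*e_1$, because this field satisfies \eqref{vac}, is tangent to the boundary, and has constant fluxes by conservation of volume. In both cases, $u$ solves the Euler equations with a constant pressure on the interface. We subtract this constant from $q$. Since $u_0=0$, we have $\curl u=0$.

\subsection{An equation for the surface velocity}

Let $(x',0)+\zeta(t,x')$ be the position of the particle that starts at $(x',b(x'))$, and let $v=\pa_t\zeta$. Then $\zeta(0)=be_3$ and $v(0)=0$. As in \cite{Wu}, we differentiate the relation $\pa_tv=-\na q-ge_3$ in time. With $p=(\pa_t+u\cdot\na)q$, we find
\begin{equation}\label{vtt}
\pa_t^2v=-\na p+(\na q\cdot\na)u\quad\mbox{on the interface.}
\end{equation}
The right side is determined by $(\zeta,v)$ through three elliptic problems:
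$$\begin{array}{lll}
\mbox{in the fluid}&\mbox{on the interface}&\mbox{on }x_3=1\\[3pt]
\Delta u=0,&u=v,&u_3=\pa_3u_1=\pa_3u_2=0,\\
\Delta q=-\tr(\na u)^2,&q=0,&\pa_3q=-g,\\
\Delta p=2\tr(\na u)^3+4\tr(\na u\,\na^2q),\quad&p=0,&\pa_3p=-g\,\pa_3u_3 .
\end{array}$$
We pull them back to $\T^2\times(0,1)$ by the identity plus the harmonic extension of $\zeta$ that vanishes at $x_3=1$. As in Step 1 of Lemma \ref{lem:cancel}, $u,q,p\in H^5$ are analytic functions of $(\zeta,v)$ near zero in $H^{9/2}\times H^{9/2}$. So the right side of \eqref{vtt} is analytic with values in $H^{7/2}$. It commutes with translations and vanishes for $v=0$.

We compute its differential at zero, where $q=-gx_3$. For a Fourier mode $v$ of frequency $k$, the first order terms are
$$u_{1,2}=v_{1,2}\frac{\cosh(|k|(1-x_3))}{\cosh|k|},\qquad u_3=v_3\frac{\sinh(|k|(1-x_3))}{\sinh|k|},\qquad p=gv_3\frac{\sinh(|k|x_3)}{\sinh|k|\cosh|k|}.$$
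Here and below, expressions at $k=0$ are defined as limits. At $x_3=0$, we get $-\na p-g\pa_3u=\lambda_k^2v$, with $\lambda_k=(g|k|\tanh|k|)^{1/2}$. Hence the Fourier coefficients of $v$ satisfy
\begin{equation}\label{ode}
\pa_t^2\hat v-\lambda_k^2\hat v=\hat Q,\qquad Q=\sum_{l\ge2}Q_l[(\zeta,v),\dots,(\zeta,v)].
\end{equation}
Each $Q_l$ is an $l$-linear map from $H^{9/2}$ to $H^{7/2}$, of norm at most $C^l$, that commutes with translations.

At $t=0$, the function $q+gx_3$ is harmonic, equals $gb$ on the interface, and has zero normal derivative on the wall. Schauder estimates give $\|\pa_tv(0)\|_{C^7}\le C\delta$. After decreasing $T\le1$, we have
\begin{equation}\label{small}
\|\zeta(t)\|_{C^7}\le C\delta,\qquad \|v(t)\|_{C^7}\le C\delta\,t\qquad\mbox{on }[0,T].
\end{equation}
In particular, \eqref{ode} holds on $[0,T]$ if $\delta$ is small. In the rest of this section, constants depend only on $g$.

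\subsection{Gain of regularity}

Let $\mu=\frac12(g\tanh1)^{1/2}$, so that $\mu|k|^{1/2}\le\lambda_k/2$ for all $k\in\Z^2$. For $L\ge0$, set
$$w(t,k)=\exp\big(\mu(T-t)\min(|k|,L)^{1/2}\big),\qquad \tn f_\gamma=\sum_k\langle k\rangle^\gamma\sup_{t\in[0,T]}w(t,k)|\hat f(t,k)| .$$
Let $M_L=\tn\zeta_{9/2}+\tn v_{9/2}$. By \eqref{small}, $M_L$ is finite and continuous in $L$, and $M_0\le C\delta$.

By translation invariance, $Q_l$ sends modes $k_1,\dots,k_l$ to the mode $k_1+\dots+k_l$. Also $w(t,k+k')\le w(t,k)w(t,k')$. Hence $\tn Q_{7/2}\le\sum_{l\ge2}(CM_L)^l$. There is therefore $c_0\in(0,1]$ such that
\begin{equation}\label{Q}
\tn Q_{7/2}\le CM_L^2\quad\mbox{if }M_L\le c_0 .
\end{equation}
Assume that $M_L\le c_0$. We solve \eqref{ode} as a boundary value problem in time:
\begin{equation}\label{green}
\hat v(t)=\frac{\sinh\lambda_kt}{\sinh\lambda_kT}\,\hat v(T)-\int_0^T\frac{\sinh(\lambda_kt_-)\,\sinh(\lambda_k(T-t_+))}{\lambda_k\sinh\lambda_kT}\,\hat Q(t')\,dt',
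\end{equation}
where $t_-=\min(t,t')$ and $t_+=\max(t,t')$. The first factor is at most $e^{-\lambda_k(T-t)}$. The kernel is at most $e^{-\lambda_k|t-t'|}/(2\lambda_k)$ if $k\ne0$, and at most $1$ if $k=0$. Since $w(t,k)\le w(t',k)e^{\lambda_k|t-t'|/2}$, we get
$$\sup_tw|\hat v|\le|\hat v(T)|+C\langle k\rangle^{-1}\sup_tw|\hat Q| .$$
By \eqref{small} and \eqref{Q}, $\tn v_{9/2}\le C(\delta+M_L^2)$.

Next we differentiate \eqref{green} at $t=0$. As $xe^{x/2}\le C\sinh x$ for $x\ge0$, we find
$$w(0,k)\,|\pa_t\hat v(0)|\le CT^{-1}|\hat v(T)|+\sup_tw|\hat Q| .$$
So $\tn{\pa_tv(0)}_{7/2}\le C(\delta+M_L^2)$. The vector $\pa_tv(0)+ge_3=-\na q$ is normal to the initial interface, which means that
$$g\,\pa_ib=-\pa_tv_i(0)-\pa_tv_3(0)\,\pa_ib,\qquad i=1,2 .$$
The norm $\tn\cdot_{7/2}$ is an algebra norm up to a constant, and $\tn{\na b}_{7/2}\le CM_L\le C$. Since also $|\hat b(0)|\le C\delta$, we obtain $\tn b_{9/2}\le C(\delta+M_L^2)$. Finally, $\zeta=be_3+\int_0^tv$ and $w$ is nonincreasing in $t$. So $\tn\zeta_{9/2}\le\tn b_{9/2}+\tn v_{9/2}$.

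We have shown that $M_L\le c_0$ implies $M_L\le C(\delta+M_L^2)$. If $\delta$ is small, continuity in $L$ gives $M_L\le2C\delta$ for all $L$. Letting $L\to\infty$, we find
$$\sum_ke^{\mu T|k|^{1/2}}|\hat b(k)|<\infty .$$
Thus $b\in G^2(\T^2)$, and Theorem \ref{thm2} is proved. \hfill$\square$

\section{Conclusions}

The Gevrey class $2$ is the largest Gevrey class in which the incompressible plasma--vacuum problem has smooth solutions for all data. Three questions are not settled here.
\begin{itemize}
\item Theorem \ref{thm2} concerns data for which both stability conditions fail. We make no claim on the optimal regularity when the Taylor sign holds and a nonzero vacuum field is collinear with $B$ at some points.
\item In the direction normal to the boundary we propagate only $H^s$ regularity, and our lifespan may depend on $s$.
\item Lemma \ref{lem:cancel} uses the elliptic equation for the pressure. The compressible problem would need a different cancellation.
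\end{itemize}

\appendix

\section{Classical inequalities}\label{app:classical}

We use elliptic regularity on smooth domains, for which we refer to \cite{Tay}, and in particular the estimate
\begin{equation}\label{divcurl}
\|v\|_{H^s(\Om)}\le C\big(\|v\|_{L^2}+\|\dv v\|_{H^{s-1}}+\|\curl v\|_{H^{s-1}}+\|v\cdot n\|_{H^{s-1/2}(\pa\Om)}\big).
\end{equation}
If $f$ vanishes on $\Gamma$, then $f/y=\int_0^1\pa_yf(x',\theta y)\,d\theta$. This gives Hardy's inequality on each side of the collar:
\begin{equation}\label{hardy}
\|f/y\|_{H^{s-1}}\le C\|f\|_{H^s}.
\end{equation}
For a smooth vector field $a$ on $\Gamma$, the commutator of $\pa_a$ with $(1-\Delta_\Gamma)^{\sigma/2}$ has order $\sigma$. So, for some $k$ depending on $\sigma$,
\begin{equation}\label{skew}
\big|(\pa_af,f')_{H^\sigma}+(f,\pa_af')_{H^\sigma}\big|\le C\|a\|_{C^k}|f|_\sigma|f'|_\sigma .
\end{equation}

A Lipschitz field $V$ tangent to $\pa\Om$ can be written $\sum_kc_kZ_k$, with $|c_k|\le C\|V\|_{\mathrm{Lip}}$. For $|\alpha|\le s$, we also have $\|[\pa^\alpha,\pa_V]f\|_{L^2}\le C\|V\|_{H^s}\|f\|_{H^s}$. Therefore
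\begin{equation}\label{product}
\|\pa_Vf\|_{H^s}\le C\|V\|_{H^s}\Big(\|f\|_{H^s}+\sum_k\|Z_kf\|_{H^s}\Big).
\end{equation}
By Friedrichs' lemma, with mollifiers shifted towards the interior, smooth functions are dense for each norm $\sum_{|I|\le\ell}\|Z_If\|_{H^s}$. The same holds for tangent vector fields, after subtracting an extension of the normal trace of the approximation.

The flow of $Z_k$ acts as a strongly continuous group on each of our Sobolev spaces $Y$. Taylor's formula for this group gives
\begin{equation}\label{landau}
\|Z_kf\|_Y^2\le C\|f\|_Y\big(\|f\|_Y+\|Z_k^2f\|_Y\big).
\end{equation}

We finally compare \eqref{norm} with the usual Gevrey class. Consider the norms
$$\sum_\alpha\frac{\tau^{|\alpha|}}{\alpha!\,|\alpha|!}\|\pa^\alpha f\|_{L^\infty},\qquad \tau\in[\tau_1/2,\tau_1],$$
with $\tau_1$ small. A first order operator with $G^2$ coefficients acts from the radius $\tau$ to the radius $\tau'<\tau$ with norm at most $C(\tau-\tau')^{-2}$. Taking $j$ equal steps, a product of $j$ such operators has norm at most $(Cj^2)^j$. So a $G^2$ tensor satisfies $\|Z_If\|_Y\le C^{|I|+1}|I|!^2$, and its norms \eqref{norm} are finite for small $\tau$. Conversely, every $G^2$ vector field on $\Gamma$ is a combination of the $Z_k$ with $G^2$ coefficients. By Lemma \ref{lem:seq}, it satisfies the same bound in the scale $\|\cdot\|_{\tau,0}$. The same iteration shows that a function on $\Gamma$ with finite norm \eqref{norm} is of class $G^2$.

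\section{Proof of Lemma \ref{lem:gevrey}}\label{app:gevrey}

{\em Relabelling.} The construction of Section \ref{sec:statements} uses four fixed objects on the reference domain:
\begin{itemize}
\item the map $\psi_0=\id$;
\item the direction $\nu_0=\nu:\Gamma\to\R^3$ in which $h$ is measured;
\item the Euclidean metric $\gamma$, which enters \eqref{psi} and $\na_\Gamma$;
\item the form $\beta_0=\beta(0)$.
\end{itemize}
We let $\mathbf p=(\psi_0,\nu_0,\gamma,\beta_0)$ vary in a small $H^{s+4}$ neighbourhood of this value, under the linear constraints
\begin{equation}\label{constraints}
\gamma(\pa_y,\cdot)=0\ \mbox{ on }T\Gamma,\qquad d\beta_0=0,\qquad \beta_0=0\ \mbox{ on }T\Gamma\times T\Gamma .
\end{equation}
We replace $\id$, $\nu$ and $\beta(0)$ by $\psi_0$, $\nu_0$ and $\beta_0$ in all definitions. In \eqref{psi}, we use the Laplacian of $\gamma$ and the condition $\pa_y\psi=|\pa_y|_\gamma\,n\circ\psi$. In \eqref{defP}, we use the connection of $\gamma|_\Gamma$.

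By \eqref{constraints}, $H$ is still divergence free and tangent to the interface. The vector $\pa_y\psi$ is still normal to the interface and the same on both sides. So the proof of Lemma \ref{lem:cancel} applies, with a factor $|\pa_y|_\gamma$ in its last identity. Thus $\cM$ is analytic in $W=(U,\mathbf p)$, with $\|d^l\cM(W)\|\le C_*^{l+1}l!$.

Let $\Phi_\theta$ be the flow of some $Z_k$. It preserves $\Om$, $\hOm$ and the direction of $\pa_y$ along $\Gamma$. So it preserves \eqref{constraints}. If we replace $W$ by its pull-back $\Phi_\theta^*W$, then $\psi$ becomes $\psi\circ\Phi_\theta$, and the physical domains and fields do not change. Hence
$$\cM(\Phi_\theta^*W)=\Phi_\theta^*\cM(W)\quad\mbox{for small }\theta .$$
The differentials of $\cM$ satisfy the corresponding identity. If $W$ and $Z_kW$ belong to our Sobolev space, then $\theta\mapsto\Phi_\theta^*W$ is $C^1$ with values in that space. Differentiating at $\theta=0$ and iterating, we obtain, for $|I|\ge1$,
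\begin{equation}\label{chain}
Z_I\cM(W)=\sum_{l\ge1}\frac1{l!}\sum_{(I_1,\dots,I_l)}d^l\cM(W)[Z_{I_1}W,\dots,Z_{I_l}W].
\end{equation}
The inner sum runs over the ordered splittings of $I$ into $l$ nonempty subwords.

\medskip\noindent
{\em Summation.} We now give $\mathbf p$ its original value. Counting as in \eqref{count}, we get for $j\ge1$
$$[\cM(W)]_j\le\sum_{l\ge1}C_*^{l+1}\sum_{\substack{j_1+\dots+j_l=j\\ j_1,\dots,j_l\ge1}}[W]_{j_1}\cdots[W]_{j_l}.$$
Since all $j_i\ge1$, we have $j!\ge l!\,j_1!\cdots j_l!$. Also $(1+j)^r\le l^r\sum_i(1+j_i)^r$. Therefore
$$\|\cM(W)\|_r\le C_*+\|W\|_r\sum_{l\ge1}\frac{C_*^{l+1}\,l^{r+1}}{l!}\,\|W\|_0^{\,l-1},$$
where only the terms $j\ge1$ are needed in the norms of $W$. The series converges for every value of $\|W\|_0$. Since $\|\mathbf p\|_{\tau_0,7}<\infty$, this is the first inequality of the lemma.

For the second, we apply $Z_I$ to $d\cM(W)\dot W$, with $\dot W=(U-U',0)$. The same counting, with $(1+j)^r\le\prod_i(1+j_i)^r$, gives
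$$\|d\cM(W)\dot W\|_r\le\|\dot W\|_r\sum_{l\ge0}\frac{(l+1)\,C_*^{l+2}}{l!}\,\|W\|_r^{\,l}.$$
We integrate along the segment from $U'$ to $U$, which lies in the convex set $\cU$. \hfill$\square$

\end{document}
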